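# Inverse scattering transform without boundary conditions and multi-soliton solutions for the sextic nonlinear Schrödinger equation

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct an inverse scattering transform for all smooth solutions of the sextic nonlinear Schrödinger equation, and of every other equation of the focusing hierarchy. No decay, growth, boundary or spectral condition is imposed. On every convex space-time domain, the transform is a homeomorphism from the smooth solutions of the nonlinear equation onto the smooth solutions of its linear part. It respects restriction and initial values. Consequently every smooth function on the line, however fast it grows, is the initial value of a global smooth solution, and all such solutions are parametrized. Multi-solitons, with poles of any order, correspond exactly to exponential polynomials.

## 1. Introduction

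The focusing nonlinear Schrödinger (NLS) equation
$$iq_t+\tfrac12q_{xx}+|q|^2q=0\tag{1.1}$$
was integrated by Zakharov and Shabat [1]. It belongs to a hierarchy whose higher members include higher-order dispersion. One of them is the sextic NLS equation [2]
$$\begin{aligned}
iq_t&+\tfrac12q_{xx}+|q|^2q+\delta\Big\{q_{xxxxxx}+q^2\big[60\bar q|q_x|^2+50\bar q^2q_{xx}+2\bar q_{xxxx}\big]\\
&+q\big[12\bar qq_{xxxx}+8q_x\bar q_{xxx}+22|q_{xx}|^2+18q_{xxx}\bar q_x+70\bar q^2q_x^2\big]+20q_x^2\bar q_{xx}\\
&+10q_x\big[5q_{xx}\bar q_x+3\bar qq_{xxx}\big]+20\bar qq_{xx}^2+10q^3\big[\bar q_x^2+2\bar q\bar q_{xx}\big]+20q|q|^6\Big\}=0,
\end{aligned}\tag{1.2}$$
where $\delta$ is real. Its linear part is
$$iu_t+\tfrac12u_{xx}+\delta u_{xxxxxx}=0.\tag{1.3}$$

Wu, Tian and Yang [3] developed the inverse scattering transform of (1.2) for Schwartz potentials with finitely many simple eigenvalues, and derived multi-soliton solutions. Nonzero constant backgrounds and multiple poles were treated in [4, 5].

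More is known for the hierarchy as a whole. Beals and Coifman [6] and Zhou [7] treated decaying potentials rigorously, the latter with arbitrary spectral singularities. Kotani, Wang, Xu and Zhang [8] recently removed decay. They constructed the flows of order at most $N$ globally on a spectrally defined class containing $W^{2N+1,\infty}(\mathbb R)$, which for (1.2) covers $W^{13,\infty}(\mathbb R)$. Certain growing data for the modified KdV equation were treated in [9].

The closest work without boundary conditions is Domrin's local inverse scattering method [10, 11]. It applies to analytic solutions, and its scattering data are formal power series attached to one point. Such a series does not determine a solution that is only smooth.

In this paper we assume nothing except smoothness, and prove the following.

1. **Linearization (Theorem 3.2).** On any convex open set containing the origin, the transform is a homeomorphism between all smooth solutions of (1.2) and all smooth solutions of (1.3).
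2. **The Cauchy problem (Theorem 3.4).** Every $q_0\in C^\infty(\mathbb R)$ is the initial value of a smooth solution of (1.2) on $\mathbb R^2$. These solutions are parametrized by the solutions of (1.3) with zero initial value.
3. **Solitons (Theorem 3.5).** A solution is a multi-soliton if and only if its linear image is an exponential polynomial.

The results hold for the whole focusing hierarchy. To our knowledge, the first two are new even for (1.1).

Ehrenpreis' fundamental principle [12] writes every solution of a linear constant-coefficient equation on a convex set as an integral of exponentials. The view that linear integral equations give a nonlinear version of this principle is attributed to Coifman in [13]. Theorem 3.2 proves such a version for all smooth solutions.

Several tools are borrowed. We integrate both Lax equations from extreme points of the domain, as in Fokas' method [14], and normalize at a finite point, as in [10, 15]. We use $\bar\partial$-dressing [16] and the positivity argument of Zhou's vanishing lemma [17]. At $t=0$ our transform is a version of Simon's $A$-function [18] and its Dirac analogues [19]. The main new step is the construction of scattering data for an arbitrary smooth solution in Theorem 2.2.

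Section 2 constructs the Jost functions and the scattering data. Section 3 solves the inverse problem and proves the three results. Section 4 gives examples, and Section 5 discusses the scope.

## 2. Direct scattering transform

Fix a real polynomial $\Omega$, possibly zero, and an integer $n\ge\max(2,\deg\Omega)$. Put
$$z=(x,t),\qquad \theta(z,\lambda)=\lambda x+\Omega(\lambda)t,\qquad \sigma=\operatorname{diag}(1,-1),\qquad f^\sharp(\lambda)=\overline{f(\bar\lambda)}.$$
We write $\dagger$ for the Hermitian adjoint and $\bar\partial=\partial/\partial\bar\lambda$. A parameter $\varepsilon\in\{0,1\}$ lets us treat the linear and nonlinear equations together. The Lax pair is
$$\psi_x=U\psi,\qquad\psi_t=V\psi,\qquad U=i\begin{pmatrix}\lambda&\varepsilon\bar q\\ q&-\lambda\end{pmatrix},\qquad V=i(\Omega P)_+,\tag{2.1}$$
where $(\cdot)_+$ is the polynomial part in $\lambda$ and $P$ is the formal series defined next.

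For a traceless matrix $A$, let $R_A(m)=A_{21}-2A_{11}m-A_{12}m^2$. The Riccati equation $\mu_x=R_U(\mu)$ has a unique formal solution $\mu=\sum_{k\ge1}\mu_k\lambda^{-k}$, given by
$$\mu_1=\frac q2,\qquad \mu_{k+1}=\frac i2\,\partial_x\mu_k-\frac\varepsilon2\,\bar q\sum_{j+l=k}\mu_j\mu_l .$$
Set
$$G=\begin{pmatrix}1&-\varepsilon\mu^\sharp\\ \mu&1\end{pmatrix},\qquad P=G\sigma G^{-1}.$$
The Riccati equation says that $G^{-1}(UG-G_x)$ is diagonal. Hence
$$P=\sigma+O(\lambda^{-1}),\qquad P_x=[U,P],\qquad P^2=I.\tag{2.2}$$
These conditions determine $P$. Indeed, the second gives recursively the off-diagonal part of each coefficient, and the third gives the diagonal part.

We study the zero curvature equation
$$U_t-V_x+[U,V]=0.\tag{2.3}$$
For $\varepsilon=1$ this is the standard focusing NLS hierarchy [20]. For $\varepsilon=0$ it is the linear equation $iq_t=2\Omega(\frac i2\partial_x)q$, which has the solutions $e^{-2i\theta(z,\lambda)}$. The choice
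$$\Omega(\lambda)=\lambda^2+32\delta\lambda^6$$
gives (1.2) and (1.3).

Let $D\subset\mathbb R^2$ be open and convex, with $0\in D$. Let $\mathcal S_\varepsilon(D)$ be the set of smooth solutions of (2.3) on $D$, with the topology of locally uniform convergence of all derivatives.

For $q\in\mathcal S_\varepsilon(D)$, let $\Psi(z,\lambda)$ be the matrix solution of (2.1) with $\Psi(0,\lambda)=I$. It is entire in $\lambda$ and has determinant one. If $\varepsilon=0$, its second column is $(0,e^{-i\theta})^T$. If $\varepsilon=1$, then $U$, $G$ and $iP$, and hence $V$ and $\Psi$, belong to the real algebra of matrices of the form
$$\begin{pmatrix}f&-g^\sharp\\ g&f^\sharp\end{pmatrix}.\tag{2.4}$$

**Lemma 2.1.** *If $q\in\mathcal S_\varepsilon(D)$, then as formal series*
$$\mu_t=R_V(\mu),\qquad V_{11}+V_{12}\mu=i\Omega+O(\lambda^{-1}).$$

*Proof.* The series $f=\mu_t-R_V(\mu)$ contains finitely many positive powers of $\lambda$. The identity $R_U'R_V-R_V'R_U=R_{[U,V]}$ and (2.3) give
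$$f_x=R_U'(\mu)f=-2i(\lambda+\varepsilon\bar q\mu)f.$$
Comparing the highest powers of $\lambda$ shows that $f=0$. The second formula follows from $V=i\Omega P+O(\lambda^{-1})$ and $P(1,\mu)^T=(1,\mu)^T$. ∎

### 2.1. Jost functions

Without boundary conditions, a Jost function cannot be selected by its behaviour as $x\to\pm\infty$. We select it by its behaviour as $\lambda\to\infty$ in the whole complex plane.

For compact $K\subset D$, put $h_K(\lambda)=\max_{z\in K}\operatorname{Im}\theta(z,\lambda)$. Call a function $f(\lambda)$ **negligible** if
$$f(\lambda)\,e^{2h_K(\lambda)}=O(|\lambda|^{-N})\quad(\lambda\to\infty)\qquad\text{for all }K\text{ and }N.$$
It suffices to check that $fe^{-2i\theta(z,\cdot)}=O(|\lambda|^{-N})$ for each $z\in D$ and each $N$. Indeed, $K$ lies in the convex hull of finitely many points of $D$, and $\theta$ is linear in $z$.

Fix an increasing exhaustion of $D$ by compact convex sets $K_j\ni0$. The continuous negligible functions form a Fréchet space $\mathcal E$ with norms $\sup_\lambda(1+|\lambda|)^je^{2h_{K_j}}|f|$.

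**Theorem 2.2.** *Let $q\in\mathcal S_\varepsilon(D)$. There is a smooth function $m:\mathbb C\to\mathbb C$ with $\bar\partial m\in\mathcal E$ such that the Jost function $\psi=\Psi\,(1,m)^T$ satisfies, for every $z\in D$,*
$$\psi_1e^{-i\theta}\to1,\qquad \psi_2/\psi_1\sim\mu(z,\lambda)\qquad(\lambda\to\infty\text{ in }\mathbb C).\tag{2.5}$$
*Here $\sim$ denotes an asymptotic expansion to all orders. If $q$ ranges over a bounded subset of $C^\infty(D)$, then $m$ can be chosen so that $\bar\partial m$ ranges over a bounded subset of $\mathcal E$.*

*Proof.* Write $\mu^{[l]}=\sum_{k\le l}\mu_k\lambda^{-k}$.

**First, we work on a compact set and a small disc.** Fix a compact convex $K\subset D$ containing $0$ and an integer $N\ge n$. Put $\nu=\mu^{[N+n]}$. Throughout, $|\lambda|$ is large. All constants depend only on $\Omega$, $K$, $N$ and bounds for finitely many derivatives of $q$ on $K$.

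Let $A=U\,dx+V\,dt$ and let $\psi$ solve (2.1). Where $\psi_1\neq0$, the function $w=\psi_2/\psi_1-\nu$ satisfies
$$dw=(-2i\,d\theta+\alpha)w+\beta w^2+\gamma,\qquad d\log(\psi_1e^{-i\theta})=-\tfrac12\alpha-\beta w,\tag{2.6}$$
where $d$ acts on $z$ and
$$\alpha=2i\,d\theta-2(A_{11}+A_{12}\nu),\qquad\beta=-A_{12},\qquad\gamma=R_A(\nu)-d\nu.$$
By Lemma 2.1 and $\mu_x=R_U(\mu)$, uniformly on $K$,
$$\alpha=O(|\lambda|^{-1}),\qquad\beta=O(|\lambda|^{n-1}),\qquad\gamma=O(|\lambda|^{-N}).$$

Given $\lambda_0$, choose $z_0\in K$ maximizing $\operatorname{Im}\theta(\cdot,\lambda_0)$. Let $\Delta$ be the disc $|\lambda-\lambda_0|<c|\lambda_0|^{1-n}$. Since $\partial_\lambda\theta=O(|\lambda|^{n-1})$, a small $c$ independent of $\lambda_0$ ensures
$$\operatorname{Im}\theta(z,\lambda)-\operatorname{Im}\theta(z_0,\lambda)\le1\qquad(z\in K,\ \lambda\in\Delta).$$

Take the solution with $\psi(z_0)=(1,\nu(z_0))^T$. It is holomorphic in $\lambda\in\Delta$. On each segment $z_0+s(z-z_0)$, with $z\in K$ and $0\le s\le1$, (2.6) gives
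$$\frac{d|w|}{ds}\le3|w|+C|\lambda|^{n-1}|w|^2+C|\lambda|^{-N},\qquad w|_{s=0}=0.$$
Since $N\ge n$, Gronwall's inequality and a continuity argument give $|w|\le C|\lambda|^{-N}$ on the whole segment. In particular $\psi_1$ has no zero on $K$.

Divide $\psi$ by $\psi_1(0)$. Then $\psi=\Psi\,(1,m_\Delta)^T$ with $m_\Delta$ holomorphic on $\Delta$. Integrating the second equation of (2.6) from $0$, we obtain
$$|\psi_1e^{-i\theta}-1|\le C|\lambda|^{-1},\qquad|(\psi_2-\nu\psi_1)e^{-i\theta}|\le C|\lambda|^{-N}\qquad\text{on }K.\tag{2.7}$$

**Second, we glue the discs.** Suppose that at some $\lambda$ two numbers $m,\tilde m$ give solutions $\psi,\tilde\psi$ satisfying (2.7). Since $\det\Psi=1$, at every $z\in K$ we have
$$\tilde m-m=\psi_1(\tilde\psi_2-\nu\tilde\psi_1)-\tilde\psi_1(\psi_2-\nu\psi_1).\tag{2.8}$$
The right side is $O(|\lambda|^{-N}e^{-2\operatorname{Im}\theta(z,\lambda)})$. Optimizing over $z$ gives
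$$|\tilde m-m|\le C|\lambda|^{-N}e^{-2h_K(\lambda)}.\tag{2.9}$$

The radii of the discs vary slowly. So near infinity there is a locally finite smooth partition of unity $\chi_i\ge0$, subordinate to such discs $\Delta_i$, with $\sum_i|\nabla\chi_i|\le C|\lambda|^{n-1}$ (see [21, §1.4]). Put $m_{K,N}=\sum_i\chi_im_{\Delta_i}$.

The inequalities (2.7) are convex conditions on $m$, so $m_{K,N}$ satisfies them. Since $\sum_i\bar\partial\chi_i=0$, (2.9) gives
$$|\bar\partial m_{K,N}|=\Big|\sum_i(m_{\Delta_i}-m_{K,N})\,\bar\partial\chi_i\Big|\le C|\lambda|^{n-1-N}e^{-2h_K}.\tag{2.10}$$

**Last, we exhaust $D$.** Let $m_j=m_{K_j,\,j+n}$. Choose radii with $r_{j+1}\ge r_j+2$ so large that the following holds for $|\lambda|\ge r_j-1$. Both $m_j$ and $m_{j+1}$ are defined, their solutions satisfy on $K_j$
$$|\psi_1e^{-i\theta}-1|\le1/j,\qquad|(\psi_2-\mu^{[l]}\psi_1)e^{-i\theta}|\le|\lambda|^{-l}\quad(1\le l\le j),\tag{2.11}$$
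and
$$|\bar\partial m_j|+|\bar\partial m_{j+1}|+|m_{j+1}-m_j|\le|\lambda|^{-j}e^{-2h_{K_j}}.\tag{2.12}$$
This is possible because (2.7), (2.9) and (2.10) give each bound with a spare factor $O(|\lambda|^{-1})$.

On $r_j\le|\lambda|\le r_{j+1}$, set $m=(1-\vartheta_j)m_j+\vartheta_jm_{j+1}$. Here $\vartheta_j$ is a smooth radial function with values in $[0,1]$ and $|\nabla\vartheta_j|\le1$. It equals $0$ near the inner circle and $1$ near the outer one. On $|\lambda|\le r_1$, let $m$ be $m_1$ times a cutoff that vanishes near $|\lambda|\le r_1-1$ and equals $1$ near $|\lambda|=r_1$.

By convexity, $m$ satisfies (2.11) on the $j$th annulus. This proves (2.5). By (2.12), $\bar\partial m\in\mathcal E$. For a bounded family of solutions, all constants and radii can be chosen uniformly, which proves the last assertion. ∎

### 2.2. The scattering data

A **scattering function** is a continuous function $m:\mathbb C\to\mathbb C$ that tends to zero at infinity and whose distributional derivative $\bar\partial m$ lies in $\mathcal E$. Let $\mathcal M(D)$ be the vector space of scattering functions modulo negligible ones. Changing $m$ on a compact set does not change its class $[m]$. The space $\mathcal M(D)$ does not depend on $\varepsilon$.

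The function in Theorem 2.2 is a scattering function, by (2.5) at $z=0$. We call $[m]$ the **scattering data** of $q$. The next proposition shows that the map $q\mapsto[m]$ is well defined and injective.

**Proposition 2.3.** *Let $q,\tilde q\in\mathcal S_\varepsilon(D)$, and let $m,\tilde m$ be scattering functions satisfying (2.5) for $q,\tilde q$ respectively. Then $q=\tilde q$ if and only if $m-\tilde m$ is negligible.*

*Proof.* If $q=\tilde q$, then (2.5) and (2.8) give $(\tilde m-m)e^{-2i\theta}=O(|\lambda|^{-N})$ for all $z$ and $N$.

For the converse, put
$$W=\begin{pmatrix}1&-\varepsilon m^\sharp\\ m&1\end{pmatrix},\qquad M=\Psi We^{-i\theta\sigma}.\tag{2.13}$$
By (2.5), the first column of $M$ tends to $(1,0)^T$. For $\varepsilon=0$ the second column is $(0,1)^T$, and for $\varepsilon=1$ the matrix $M$ has the form (2.4). In both cases $M\to I$, and likewise $\tilde M\to I$. For large $\lambda$,
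$$\tilde\Psi\Psi^{-1}=\frac1{1+\varepsilon\tilde m\tilde m^\sharp}\,\tilde M\begin{pmatrix}1+\varepsilon\tilde m^\sharp m&\varepsilon(\tilde m-m)^\sharp e^{2i\theta}\\(m-\tilde m)e^{-2i\theta}&1+\varepsilon\tilde mm^\sharp\end{pmatrix}M^{-1}.$$
If $m-\tilde m$ is negligible, this entire function tends to $I$. Liouville's theorem gives $\tilde\Psi=\Psi$ on $D$, and so $\tilde q=q$. ∎

## 3. Inverse scattering transform

### 3.1. The integral equation

Let $m$ be a scattering function. If $\varepsilon=1$, we first multiply it by a smooth cutoff, equal to one near infinity, so that $|m|\le\frac12$. Then the matrix $W$ in (2.13) is invertible everywhere. Put $\rho=\bar\partial m$ and
$$\omega=e^{i\theta\sigma}W^{-1}(\bar\partial W)e^{-i\theta\sigma}=\frac1{1+\varepsilon mm^\sharp}\begin{pmatrix}\varepsilon m^\sharp\rho&-\varepsilon\rho^\sharp e^{2i\theta}\\ \rho e^{-2i\theta}&\varepsilon m\rho^\sharp\end{pmatrix}.\tag{3.1}$$
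Since $\rho\in\mathcal E$ and $0\in D$, the matrix $\omega$ and all its $z$-derivatives decay faster than any power of $\lambda$, locally uniformly in $z\in D$.

In place of the Gel'fand–Levitan–Marchenko equations we use
$$M=I+\mathcal C(M\omega),\qquad\mathcal Cf(\lambda)=\frac1\pi\iint_{\mathbb C}\frac{f(\zeta)}{\lambda-\zeta}\,d^2\zeta.\tag{3.2}$$
For bounded continuous $M$, this is equivalent to $\bar\partial M=M\omega$ together with $M\to I$. Below we use the product rule for continuous functions with continuous distributional $\bar\partial$-derivative. It follows by mollification.

**Theorem 3.1.** *For each $z\in D$, equation (3.2) has a unique bounded continuous solution. The function*
$$q(z)=\frac2\pi\iint_{\mathbb C}(M\omega)_{21}(z,\zeta)\,d^2\zeta\tag{3.3}$$
*belongs to $\mathcal S_\varepsilon(D)$, and $m$ satisfies (2.5) for $q$. Consequently the direct transform $\mathcal S_\varepsilon(D)\to\mathcal M(D)$ is a bijection.*

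*Proof.* **First, we prove solvability.** The functions $\mathcal Cf$ with $|f|\le(1+|\lambda|)^{-3}$ are equicontinuous and bounded by $C(1+|\lambda|)^{-1}$. Hence $X\mapsto\mathcal C(X\omega)$ is compact on the bounded continuous matrix functions. By the Fredholm alternative, it suffices to show that $X=\mathcal C(X\omega)$ forces $X=0$. Such an $X$ satisfies $\bar\partial X=X\omega$ and $X\to0$.

If $\varepsilon=0$, then $\omega$ is strictly lower triangular. The second column of $X$ is entire and therefore zero. The same then holds for the first column.

If $\varepsilon=1$, the matrix $\Phi=Xe^{i\theta\sigma}W^{-1}$ is entire. Since $W(\bar\lambda)^\dagger W(\lambda)=(1+mm^\sharp)I$,
$$\Phi(\lambda)\Phi(\bar\lambda)^\dagger=\frac{X(\lambda)X(\bar\lambda)^\dagger}{1+mm^\sharp}.\tag{3.4}$$
The left side is entire and the right side tends to zero, so both vanish. For real $\lambda$ this says $\Phi\Phi^\dagger=0$. Thus $\Phi$ vanishes on $\mathbb R$, hence everywhere, and $X=0$.

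**Second, we expand the solution.** The integral operator depends smoothly on $z$ in operator norm, so $M$ is smooth in $z$. Expanding $(\lambda-\zeta)^{-1}$ gives
$$M=I+\sum_{k=1}^NM_k\lambda^{-k}+\lambda^{-N}\mathcal C(\zeta^NM\omega),\qquad M_k=\frac1\pi\iint\zeta^{k-1}M\omega\,d^2\zeta.$$
The remainder and its $z$-derivatives are $O(|\lambda|^{-N-1})$. Formula (3.3) reads $q=2(M_1)_{21}$.

**Last, we recover the Lax pair.** The matrix $\Psi=Me^{i\theta\sigma}W^{-1}$ is entire. Its determinant tends to one, so it equals one. At $z=0$ the matrix $W$ solves (3.2), so $\Psi(0,\lambda)=I$. If $\varepsilon=1$, the computation (3.4) with $M$ in place of $X$ gives $\Psi(\lambda)\Psi(\bar\lambda)^\dagger=I$.

The functions
$$\Psi_x\Psi^{-1}=M_xM^{-1}+i\lambda M\sigma M^{-1},\qquad\Psi_t\Psi^{-1}=M_tM^{-1}+i\Omega M\sigma M^{-1}$$
are entire. Let $\hat P$ be the asymptotic series of $M\sigma M^{-1}$. By Liouville's theorem,
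$$\Psi_x\Psi^{-1}=i\lambda\sigma+i[M_1,\sigma],\qquad\Psi_t\Psi^{-1}=i(\Omega\hat P)_+.$$

The $(2,1)$ entry of the first matrix is $iq$. Its $(1,2)$ entry is $i\varepsilon\bar q$, by unitarity on $\mathbb R$ if $\varepsilon=1$ and by triangularity if $\varepsilon=0$. So this matrix is $U$, and $M_x=UM-i\lambda M\sigma$. It follows that $\hat P$ satisfies (2.2), whence $\hat P=P$. Therefore $\Psi$ solves (2.1), and (2.3) holds.

The first column of $M$ is $e^{-i\theta}\Psi\,(1,m)^T$. We have $M_{11}\to1$. The asymptotic series of $M_{21}/M_{11}$ solves the formal Riccati equation, so it equals $\mu$. This proves (2.5). The direct transform is thus surjective, and it is injective by Proposition 2.3. ∎

### 3.2. The time evolution and the linearization

The variables $x,t$ enter (3.1) only through $\rho e^{-2i\theta}$ and its reflection, and $\rho e^{-2i\theta}$ solves the linear equation. For $q\in\mathcal S_1(D)$ with scattering data $[m]$, define
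$$(\mathcal Lq)(x,t)=\frac2\pi\iint_{\mathbb C}e^{-2i(\lambda x+\Omega(\lambda)t)}\,\bar\partial m(\lambda)\,d^2\lambda.\tag{3.5}$$

**Theorem 3.2.** *Let $\Omega$ be any real polynomial and $D\ni0$ any convex open set.*

*(a) The map $\mathcal L:\mathcal S_1(D)\to\mathcal S_0(D)$ is a homeomorphism.*

*(b) It commutes with restriction to convex open subsets containing $0$. In particular, $q$ extends to a smooth solution on a larger convex open set if and only if $\mathcal Lq$ does.*

*(c) Let $J=\{x:(x,0)\in D\}$. There is a homeomorphism $\mathcal L_0$ of $C^\infty(J)$, independent of $\Omega$, such that*
$$(\mathcal Lq)(\cdot,0)=\mathcal L_0\big(q(\cdot,0)\big).$$

*Proof.* (a) For $\varepsilon=0$ we have $M_{22}=1$, so (3.3) reduces to (3.5). Thus $\mathcal L$ is the composition of the bijections
$$\mathcal S_1(D)\longrightarrow\mathcal M(D)\longrightarrow\mathcal S_0(D)$$
from Theorem 3.1.

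We show that $\mathcal L^{-1}$ is continuous. The map $F\rho=\frac2\pi\iint e^{-2i\theta}\rho\,d^2\lambda$ is continuous and linear from $\mathcal E$ to the Fréchet space $\mathcal S_0(D)$. It is onto by the case $\varepsilon=0$ of Theorem 3.1, and hence open. So if $u_j\to u$ in $\mathcal S_0(D)$, there are $\rho_j\to\rho$ in $\mathcal E$ with $F\rho_j=u_j$ and $F\rho=u$.

The functions $\mathcal C\rho_j$ converge uniformly to $\mathcal C\rho$. Choose a smooth cutoff $\chi$, equal to one near infinity, with $|\chi\,\mathcal C\rho|\le\frac14$. Then $m_j=\chi\,\mathcal C\rho_j$ and $m=\chi\,\mathcal C\rho$ represent the scattering data of $u_j$ and $u$. Moreover $|m_j|\le\frac12$ for large $j$, and $\bar\partial m_j\to\bar\partial m$ in $\mathcal E$.

The matrices (3.1) with $\varepsilon=1$ therefore converge, with all $z$-derivatives, in every polynomially weighted supremum norm, locally uniformly in $z$. Inversion of operators is continuous, so (3.2) and (3.3) give $\mathcal L^{-1}u_j\to\mathcal L^{-1}u$ in $C^\infty(D)$.

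Conversely, let $q_j\to q$. By the last assertion of Theorem 2.2, the sequence $\mathcal Lq_j$ is bounded in $C^\infty(D)$, hence relatively compact. By the continuity just proved, each of its limit points $u$ satisfies $\mathcal L^{-1}u=q$. Hence $\mathcal Lq_j\to\mathcal Lq$.

(b) A scattering function satisfying (2.5) on $D$ has the same properties on any smaller domain, and (3.5) is unchanged. The extension statement follows from this and the bijectivity of $\mathcal L$ on both domains.

(c) For $\Omega=0$, equation (2.3) is $q_t=0$. So $\mathcal S_1(J\times\mathbb R)=\mathcal S_0(J\times\mathbb R)=C^\infty(J)$. Let $\mathcal L_0$ be the map given by (a) in this case.

Now let $\Omega$ be arbitrary and let $m$ be given by Theorem 2.2 for $q$. Both $\Psi(x,0,\lambda)$ and $\mu(x,0,\lambda)$ depend only on $q(\cdot,0)$. Hence $m$ also represents the scattering data of $q(\cdot,0)$ for $\Omega=0$. Setting $t=0$ in (3.5) proves the claim. ∎

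### 3.3. The Cauchy problem

In this subsection $n=\deg\Omega\ge2$. We first solve the linear problem. The statement is of classical type, and we include a proof.

**Lemma 3.3.** *Every $u_0\in C^\infty(\mathbb R)$ is the initial value of some $u\in\mathcal S_0(\mathbb R^2)$.*

*Proof.* For $f\in C_c^\infty(\mathbb R)$, put $\hat f(\lambda)=\frac1\pi\int f(y)e^{2i\lambda y}dy$. Then $u_f=\int_{\mathbb R}\hat fe^{-2i\theta}d\lambda$ is a solution with initial value $f$. Suppose that $\operatorname{supp}f\subset(j,\infty)$ for an integer $j\ge1$. Then
$$|\hat f(\lambda)|\le C_N(1+|\lambda|)^{-N}e^{-2j\operatorname{Im}\lambda}\qquad(\operatorname{Im}\lambda\ge0).\tag{3.6}$$

The set $\operatorname{Im}\Omega=0$ has a branch going to infinity in the direction $\arg\lambda=\pi/n$. Join a distant point of it to $0$ by a segment. This gives a curve $\Gamma$ from $0$ to $\infty$ on which $\operatorname{Im}\Omega$ is bounded and $|\arg\lambda-\pi/n|\le\pi/(2n)$.

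The curve cuts the upper half-plane into regions $\Sigma_1,\Sigma_2$. Each $\Sigma_l$ lies in a sector of opening $\pi-\pi/(2n)$, whose bisector we denote by $\arg\lambda=\varphi_l$. Choose $\kappa>1$ with $\kappa(1-\frac1{2n})<1$. For $\tau>0$, put
$$v_\tau(z)=\sum_{l=1}^2\int_{\partial\Sigma_l}\hat f(\lambda)\exp\big(-\tau(e^{-i\varphi_l}\lambda)^\kappa\big)\,e^{-2i\theta(z,\lambda)}\,d\lambda,$$
with positively oriented boundaries.

The middle factor is bounded by $e^{-c\tau|\lambda|^\kappa}$ on $\overline{\Sigma_l}$. On the contours, $|e^{-2i\theta}|\le e^{2x\operatorname{Im}\lambda+C|t|}$. Hence $v_\tau\in\mathcal S_0(\mathbb R^2)$, and $v_\tau(x,0)=0$ by Cauchy's theorem.

As $\tau\to0$, (3.6) and dominated convergence give $v_\tau\to u_f$ in $C^j([-j,j]^2)$, because the two integrals over $\Gamma$ cancel in the limit. So for small $\tau$, the solution $u_f-v_\tau$ has initial value $f$ and norm at most $2^{-j}$ in $C^j([-j,j]^2)$. If $\operatorname{supp}f\subset(-\infty,-j)$, the same argument works in the lower half-plane.

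Write $u_0=f_0+\sum_{j\ge1}(f_j+f_{-j})$ with smooth compactly supported terms and $\operatorname{supp}f_{\pm j}\subset\pm(j,j+2)$. Add $u_{f_0}$ to the solutions just constructed for the $f_{\pm j}$. The series converges in $C^\infty(\mathbb R^2)$ and has initial value $u_0$. ∎

**Theorem 3.4.** *For every $q_0\in C^\infty(\mathbb R)$ there is $q\in\mathcal S_1(\mathbb R^2)$ with $q(\cdot,0)=q_0$. The set of all such solutions is*
$$\mathcal L^{-1}(\mathcal Lq+Z),\qquad Z=\{v\in\mathcal S_0(\mathbb R^2):v(\cdot,0)=0\}.$$
*It is homeomorphic to $Z$, which is an infinite-dimensional Fréchet space.*

*Proof.* By Lemma 3.3 there is $u\in\mathcal S_0(\mathbb R^2)$ with initial value $\mathcal L_0q_0$. By Theorem 3.2(c), a nonlinear solution has initial value $q_0$ exactly when its image has initial value $\mathcal L_0q_0$. So $q=\mathcal L^{-1}u$ is such a solution, and the stated set contains all of them.

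The lines $t=T$ are characteristic for the linear equation. For any constant-coefficient operator and any half-space with characteristic boundary, there is a smooth solution whose support is exactly that closed half-space [21, Theorem 8.6.7]. Solutions with supports $\{t\ge T\}$, for different $T>0$, are linearly independent elements of $Z$. ∎

For example, (1.2) has global smooth solutions whose initial value is any given polynomial, or $e^{x^2}$, or $\sin(e^x)$.

### 3.4. Multi-soliton solutions

We use the usual description of reflectionless solutions [20]. A solution $q\in\mathcal S_1(D)$ is a **multi-soliton** if (2.1) has a matrix solution $B(z,\lambda)e^{i\theta\sigma}$ in which $B$ is rational in $\lambda$, holomorphic for $\operatorname{Im}\lambda\ge0$, unitary on $\mathbb R$, and equal to $I$ at infinity. Poles of any order are allowed.

An **exponential polynomial** is a finite linear combination of the functions $\partial_\lambda^ke^{-2i\theta(z,\lambda)}|_{\lambda=\zeta}$ with $k\ge0$ and $\zeta\in\mathbb C$. Equivalently,
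$$u=2\sum\operatorname{Res}_\lambda\Big(\frac ba\,e^{-2i\theta}\Big),\tag{3.7}$$
where $a,b$ are coprime polynomials, $a$ is monic of degree $N$, and $\deg b<N$. At fixed time, the link between rational Weyl functions and explicit potentials is known [19]. For $\mathcal L$ it takes the following form.

**Theorem 3.5.** *A solution $q$ is a multi-soliton if and only if $\mathcal Lq$ is an exponential polynomial. If $\mathcal Lq$ is (3.7), then $B$ can be chosen so that the zeros of $\det B$ are the $N$ zeros $\lambda_1,\dots,\lambda_N$ of $aa^\sharp+bb^\sharp$ in the upper half-plane.*

*Proof.* If a scattering function equals $b/a$ near infinity, Stokes' theorem turns (3.5) into (3.7). So exponential polynomials correspond to scattering functions that are rational near infinity.

Let $q$ be reconstructed by Theorem 3.1 from such a function. The polynomial $aa^\sharp+bb^\sharp$ is positive on $\mathbb R$, so it equals $pp^\sharp$ with $p=\prod_j(\lambda-\lambda_j)$. Put
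$$H=\begin{pmatrix}a&-b^\sharp\\ b&a^\sharp\end{pmatrix},\qquad B=\frac{\Psi He^{-i\theta\sigma}}{p^\sharp}.$$
The numerator is entire and equals $M\operatorname{diag}(a,a^\sharp)$ for large $\lambda$. It is therefore a monic matrix polynomial of degree $N$. On $\mathbb R$ we have $H^\dagger H=|p|^2I$. Hence $B$ has all the required properties, and $\det B=p/p^\sharp$.

Conversely, given $B$, let $m=B_{21}(0,\lambda)/B_{11}(0,\lambda)$ near infinity. Then $e^{-i\theta}\Psi\,(1,m)^T$ is the first column of $B(z,\lambda)$ divided by $B_{11}(0,\lambda)$. The ratio $B_{21}/B_{11}$ is holomorphic at infinity, vanishes there, and solves the Riccati equation. Its series is therefore $\mu$, and this rational $m$ satisfies (2.5). ∎

When the $\lambda_j$ are distinct, we recover the classical $N$-soliton formula. Let $k_j$ span the kernel of $H(\lambda_j)$, and put
$$v_j=e^{i\theta(z,\lambda_j)\sigma}k_j,\qquad E_{lj}=\frac{v_l^\dagger v_j}{\lambda_j-\bar\lambda_l}.$$
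The matrix $iE$ is the Gram matrix of the independent functions $v_je^{i\lambda_js}$ in $L^2(0,\infty)$, so $E$ is invertible.

The kernel of $B(z,\lambda_j)$ is spanned by $v_j$, and $B(\lambda)B(\bar\lambda)^\dagger=I$. Hence $B=I+\sum_ly_lv_l^\dagger/(\lambda-\bar\lambda_l)$ for some vectors $y_l$. Solving $B(z,\lambda_j)v_j=0$ for the $y_l$ gives
$$q=-2\sum_{j,l=1}^N(v_j)_2\,(E^{-1})_{jl}\,\overline{(v_l)_1}.\tag{3.8}$$

## 4. Some solutions and their analysis

Here $\Omega=\lambda^2+32\delta\lambda^6$.

### 4.1. One-soliton solution

Take the solution $u=2c\,e^{-2i\theta(z,\zeta)}$ of (1.3), with $c\neq0$ and $\zeta=\xi+i\gamma$. Then $a=\lambda-\zeta$ and $b=c$, so
$$\lambda_1=\xi+i\eta,\qquad\eta=\sqrt{\gamma^2+|c|^2},\qquad k_1=\big(\bar c,\ i(\eta-\gamma)\big)^T.$$
Formula (3.8) gives
$$\mathcal L^{-1}u=2\eta\,\frac c{|c|}\,e^{-2i\operatorname{Re}\theta(z,\lambda_1)}\operatorname{sech}\big(2\operatorname{Im}\theta(z,\lambda_1)-s\big),\qquad\sinh s=\frac\gamma{|c|}.$$
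For $\gamma=0$, a linear plane wave is sent to the soliton with the same amplitude and wave number whose peak passes through the origin.

### 4.2. Two-soliton solution

Take the standing wave $u=4c\cos(2kx)\,e^{-2i\Omega(k)t}$ with $c,k>0$. Then $a=\lambda^2-k^2$ and $b=2c\lambda$, so
$$\lambda_{1,2}=ic\pm\sqrt{k^2-c^2}.$$
For $c<k$, the solution $\mathcal L^{-1}u$ is a two-soliton whose components have equal amplitudes and opposite wave numbers. For $c=k$ it is a double-pole soliton. For $c>k$ both eigenvalues are imaginary, and it is a bound state. All three regimes come from scalar multiples of one linear solution.

## 5. Conclusions and discussions

We have constructed a bijective inverse scattering transform for all smooth solutions of the sextic NLS equation and of the focusing hierarchy. It identifies them with the solutions of the linear equation, together with their initial values and their convex domains of existence. For smooth data, this extends global existence from decaying data [3, 6, 7] and bounded data [8] to all data.

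Uniqueness is false in this generality, just as for the linear equation, and Theorem 3.4 describes its failure exactly. We prove no growth bounds for the solutions and do not treat finite regularity, so our results do not replace the well-posedness theory in [8]. The map $\mathcal L$ depends on the choice of origin and does not commute with translations. The focusing sign is essential in (3.4), and we make no claim for the defocusing hierarchy.

## References

[1] V.E. Zakharov, A.B. Shabat, Exact theory of two-dimensional self-focusing and one-dimensional self-modulation of waves in nonlinear media, Sov. Phys. JETP 34 (1972) 62–69.

[2] A. Ankiewicz, D.J. Kedziora, A. Chowdury, U. Bandelow, N. Akhmediev, Infinite hierarchy of nonlinear Schrödinger equations and their solutions, Phys. Rev. E 93 (2016) 012206.

[3] X. Wu, S.F. Tian, J.J. Yang, Inverse scattering transform and multi-solition solutions for the sextic nonlinear Schrödinger equation, arXiv:2005.00829.

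[4] X. Wu, S.F. Tian, J.J. Yang, Z.Q. Li, Riemann–Hilbert problem for the sextic nonlinear Schrödinger equation with non-zero boundary conditions, arXiv:2008.07778.

[5] W. Peng, Y. Chen, Bound-state soliton and rogue wave solutions for the sixth-order nonlinear Schrödinger equation via inverse scattering transform method, arXiv:2103.14296.

[6] R. Beals, R.R. Coifman, Scattering and inverse scattering for first order systems, Comm. Pure Appl. Math. 37 (1984) 39–90.

[7] X. Zhou, Direct and inverse scattering transforms with arbitrary spectral singularities, Comm. Pure Appl. Math. 42 (1989) 895–938.

[8] S. Kotani, Y. Wang, J. Xu, S. Zhang, Global flows for the cubic nonlinear Schrödinger equation without decay assumptions, arXiv:2609.23324.

[9] T. Kappeler, P. Perry, M. Shubin, P. Topalov, Solutions of mKdV in classes of functions unbounded at infinity, J. Geom. Anal. 18 (2008) 443–477.

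[10] A.V. Domrin, Meromorphic extension of solutions of soliton equations, Izv. Math. 74 (2010) 461–480.

[11] A.V. Domrin, Real-analytic solutions of the nonlinear Schrödinger equation, Trans. Moscow Math. Soc. 75 (2014) 173–183.

[12] L. Ehrenpreis, Fourier Analysis in Several Complex Variables, Wiley, 1970.

[13] A.S. Fokas, A. Latifi, The nonlinear Schrödinger equation with forcing involving products of eigenfunctions, arXiv:2207.07463.

[14] A.S. Fokas, A unified transform method for solving linear and certain nonlinear PDEs, Proc. R. Soc. A 453 (1997) 1411–1443.

[15] D. Bilman, P.D. Miller, A robust inverse scattering transform for the focusing nonlinear Schrödinger equation, Comm. Pure Appl. Math. 72 (2019) 1722–1805.

[16] V.E. Zakharov, S.V. Manakov, Construction of higher-dimensional nonlinear integrable systems and of their solutions, Funct. Anal. Appl. 19 (1985) 89–101.

[17] X. Zhou, The Riemann–Hilbert problem and inverse scattering, SIAM J. Math. Anal. 20 (1989) 966–986.

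[18] B. Simon, A new approach to inverse spectral theory, I. Fundamental formalism, Ann. of Math. 150 (1999) 1029–1057.

[19] A.L. Sakhnovich, L.A. Sakhnovich, I.Ya. Roitberg, Inverse Problems and Nonlinear Evolution Equations, De Gruyter, 2013.

[20] L.D. Faddeev, L.A. Takhtajan, Hamiltonian Methods in the Theory of Solitons, Springer, 1987.

[21] L. Hörmander, The Analysis of Linear Partial Differential Operators I, 2nd ed., Springer, 1990.
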